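\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem*{ex}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Rtilde}{\widetilde{\R}}
\newcommand{\Rhat}{\widehat{\R}}
\newcommand{\tcl}[1]{\widetilde{M}\langle #1\rangle}
\newcommand{\hcl}[1]{\widehat{M}\langle #1\rangle}
\newcommand{\an}{\mathrm{an}}

\begin{document}
\title{Avoiding powers by exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Rtilde$ be an o-minimal expansion of the real field with restricted power functions. Jones and Le Gal proved that a structure lying between $\Rtilde$ and its expansion by all real powers, and having no more exponents than $\Rtilde$, has no more definable sets than $\Rtilde$. We give a short proof, by computing one value group and applying the exchange property. With one further lemma, the same argument proves the conjecture of van den Dries and Miller that motivated their theorem.
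\end{abstract}

\maketitle

\section{Introduction}

This paper is about the structures that lie between an o-minimal expansion of the real field and its expansion by power functions. They were described by Jones and Le Gal \cite{JL}, and our purpose is to give a simpler proof of their theorem. For background on o-minimality see van den Dries \cite{tame}. Throughout, parameters are allowed in definitions, and one structure is called a reduct of another (and the second an expansion of the first) if all its definable sets are definable in the other.

The question comes from a conjecture of van den Dries and Miller. Let $\R_{\an}$ be the real field with restricted analytic functions. Adding the power functions $x\mapsto x^r$ for $r\in\R$ (extended by $0$ for $x\le 0$) gives a polynomially bounded structure $\R_{\an}^{\R}$, and adding the exponential gives the larger structure $\R_{\an,\exp}$. The conjecture \cite[2.5(6)]{DM} is that no polynomially bounded structure lies strictly between the two.

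Jones and Le Gal settled the corresponding question for powers. If $\Rtilde$ is an o-minimal expansion of the real field, its field of exponents $k(\Rtilde)$ consists of those $r\in\R$ for which $x\mapsto x^r$ is definable. For $\Lambda\subseteq\R$, let $\Rtilde^{\Lambda}$ be the result of adding to $\Rtilde$ the powers with exponents in $\Lambda$. The structure $\Rtilde$ \emph{defines restricted power functions} if each $x\mapsto(1+x)^r$, with $r\in\R$, is definable on some neighbourhood of $0$.

\begin{thm}[Jones and Le Gal]\label{main}
Suppose that $\Rtilde$ is an o-minimal expansion of the real field which defines restricted power functions. Then every reduct $\Rhat$ of $\Rtilde^{\R}$ that expands $\Rtilde$ and satisfies $k(\Rhat)=k(\Rtilde)$ defines the same sets as $\Rtilde$.
\end{thm}

The idea of our proof can be seen in the simplest case.

\begin{ex}
Let $f(t)=F(t,t^{\pi})$, with $F$ definable in $\R_{\an}$. The exchange property, applied to germs at $0^+$, leaves two possibilities. Either the germ of $f$ is definable in $\R_{\an}$, or we can solve for the power: $t^{\pi}=G(t,f(t))$ for small $t>0$, with $G$ definable in $\R_{\an}$. In the second case $\pi$ is an exponent of $(\R_{\an},f)$. So a power that cannot be avoided can be recovered.
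\end{ex}

The proof in \cite{JL}, the only earlier one we know, starts by reducing to functions of one variable over a non-archimedean model, using a lemma of van den Dries \cite[Lemma 4.7]{pairs}. We keep this reduction, and include its proof. We also rely on the same two general results, Miller's description of the functions definable in $\Rtilde^{\R}$ and the Preparation Theorem of van den Dries and Speissegger, and like \cite{JL} we detect exponents with the natural valuation. The core of \cite{JL} consists of four lemmas on piecewise expressions. They align the centres of several preparations, put terms in a normal form, monomialize that form, and remove exponents one at a time by an analysis of cells. We need none of them. We work at a single point of an elementary extension, so there are no pieces to keep track of, and exchange removes the exponents.

The argument also applies to the conjecture itself. For functions of one real variable, the conjecture was proved by Soufflet \cite{Sou} and by Kuhlmann and Kuhlmann \cite{KK}, and this was extended to smaller fields of exponents in \cite{JL}. Randriambololona \cite{Ran} pointed out that it would suffice to treat unary functions in a saturated model, but showed that germs at infinity, which are what \cite{KK} controls, do not in general determine the unary definable functions. The conjecture is recorded as open in \cite{JL}, and we are not aware of a later solution. It is the case $\Rtilde=\R_{\an}^{\R}$ of the following.

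\begin{thm}\label{thm:exp}
Suppose that $\Rtilde$ is an o-minimal expansion of the real field which defines $\exp|_{[0,1]}$. Then every polynomially bounded reduct $\Rhat$ of $(\Rtilde,\exp)$ that expands $\Rtilde$ defines the same sets as $\Rtilde^{\Lambda}$, where $\Lambda=k(\Rhat)$.
\end{thm}

Section \ref{setting} reduces Theorem \ref{main} to a claim about definable closures, and deduces the claim from two lemmas proved afterwards. Section \ref{valuation} records what the Preparation Theorem says about value groups. Section \ref{adding} proves the first lemma, which adds the missing powers, and Section \ref{avoid} proves the second, which removes them again. Section \ref{exp} proves Theorem \ref{thm:exp} and plays no part in the proof of Theorem \ref{main}.

The method of closing a field under powers or logarithms by inspecting its value group is borrowed from the quantifier elimination proofs in \cite{DMM} and \cite{power}. Generators with independent values are also the basis of the study of exponential Hardy fields in \cite{KK}, which is the closest precursor of Section \ref{exp}.

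\section{The setting and the proof}\label{setting}

Let $\Rtilde$ and $\Rhat$ be as in Theorem \ref{main}, and let $\Lambda$ be their common field of exponents. If $\Rtilde$ is not polynomially bounded then it defines the exponential \cite{hard}, hence all powers, and there is nothing to prove. So we assume that it is polynomially bounded.

\begin{thm}[Miller \cite{power,basics}; see also \cite{upgrade}]\label{miller}
Let $\Rtilde$ be a polynomially bounded o-minimal expansion of the real field which defines restricted power functions. Then $\Rtilde^{\R}$ is o-minimal and polynomially bounded. For each $f:\R^n\to\R$ definable in $\Rtilde^{\R}$ there are finitely many compositions $\tau_1,\dots,\tau_m$ of $\Rtilde$-definable functions and power functions such that $f(x)\in\{\tau_1(x),\dots,\tau_m(x)\}$ for all $x$.
\end{thm}

In particular $\Rhat$ is o-minimal and polynomially bounded.

Consider elementary extensions $\Rtilde^{\R}\preceq\M\preceq\N$, with underlying sets $M\subseteq N$. Functions definable in $\Rtilde^{\R}$ extend canonically to $M$ and $N$. We write $\widetilde{\M}$ and $\widehat{\M}$ for the reducts of $\M$ corresponding to $\Rtilde$ and $\Rhat$. For $A\subseteq N$, let
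\[
\tcl{A}\subseteq\hcl{A}
\]
be the closures of $M\cup A$ under the functions definable in $\Rtilde$ and in $\Rhat$, respectively. They are subfields of $N$, equal to $M$ when $A$ is empty. Both operations are definable closure over $M$ in an o-minimal structure. So they have finite character and the \emph{exchange property} \cite[Theorem 4.1]{PS}: if $b$ is in the closure of $A\cup\{c\}$ but not in that of $A$, then $c$ is in the closure of $A\cup\{b\}$.

\begin{claim*}
For all such $\M\preceq\N$ and all $a\in N$, we have $\hcl{a}=\tcl{a}$.
\end{claim*}

Let us see that the Claim implies Theorem \ref{main}. First let $h:M\to M$ be definable in $\widehat{\M}$. By the Claim, no element of an elementary extension of $\M$ satisfies $h(y)\ne H(y)$ for all $\widetilde{\M}$-definable $H:M\to M$. By compactness, finitely many of the sets $\{y:h(y)=H(y)\}$ cover $M$. Each is a finite union of points and intervals, so $h$ is definable in $\widetilde{\M}$.

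Now we show by induction on $n$ that every $\Rhat$-definable function $\R^n\to\R$ is definable in $\Rtilde$ (this step is \cite[Lemma 4.7]{pairs}). The case $n=0$ is trivial. Let $f:\R^n\times\R\to\R$ be definable in $\Rhat$. By the previous paragraph, for every $\M$ and $x\in M^n$ there is an $\Rtilde$-definable function $F$ such that
\[
\M\models\exists z\,\forall y\;\; f(x,y)=F(z,y),
\]
where $z$ is a tuple of variables. By compactness, finitely many $F$ suffice for all $x\in\R^n$. Using an extra coordinate of $z$ to select among them, one $F$ suffices. Definable choice gives an $\Rhat$-definable map $g$ on $\R^n$ with $f(x,y)=F(g(x),y)$. By induction $g$ is definable in $\Rtilde$, and hence so is $f$. Applying this to characteristic functions gives the theorem.

It remains to prove the Claim. Call a set $B\subseteq N$ \emph{independent} if $c\notin\hcl{B\setminus\{c\}}$ for all $c\in B$. Note that this refers to the larger of the two closures.

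\begin{proof}[Proof of the Claim]
We may assume that $a\notin M$. By Lemma \ref{lem:add} there are $\theta\in M$ and an independent set $B$ containing $t=|a-\theta|$ such that $\tcl{B}$ is closed under all power functions. By Theorem \ref{miller}, it is then closed under all functions definable in $\Rhat$, so $\hcl{t}\subseteq\tcl{B}$. Lemma \ref{lem:avoid} now gives $\hcl{t}=\tcl{t}$. Since $a=\theta\pm t$, this is the Claim.
\end{proof}

\section{The valuation and the Preparation Theorem}\label{valuation}

An element $u\in N$ is a \emph{unit} if $1/n<|u|<n$ for some positive integer $n$. Let $v$ be the natural valuation on $N$, so that $v(x)=v(y)$ exactly when $x/y$ is a unit, for nonzero $x$ and $y$. For a subfield $K$ of $N$ we write $vK$ for the value group $v(K^{\times})$. The rule $r\,v(x)=v(|x|^r)$ makes $vN$ a real vector space. As $M$ is closed under all powers, $vM$ is a real subspace.

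We use the Preparation Theorem only for $\Rhat$, and only as it is stated over the reals.

\begin{thm}[van den Dries and Speissegger \cite{prep}]\label{preparation}
Let $f:\R^n\times\R\to\R$ be definable in a polynomially bounded o-minimal expansion of the real field with field of exponents $\Lambda$. Then $\R^{n+1}$ is a finite union of definable sets, on each of which
\[
f(x,y)=|y-\theta(x)|^{\lambda}\,c(x)\,u(x,y),\qquad y\neq\theta(x),\qquad |u(x,y)-1|<\tfrac12,
\]
for some $\lambda\in\Lambda$ and some definable functions $\theta$, $c$ and $u$.
\end{thm}

For a given $f$, these finitely many formulas remain true in $\N$. Let $K=\hcl{A}$ and $a\in N$. Every nonzero $b\in\hcl{A\cup\{a\}}$ has the form $f(x,a)$, with $f$ definable in $\Rhat$ and $x$ a tuple from $K$. Since $\theta(x)$ and $c(x)$ lie in $K$, we get
\begin{equation}\label{eq:prep}
v(b)\in vK+\Lambda\, v(a-\theta)\quad\text{for some }\theta\in K\setminus\{a\}.
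\end{equation}
The following consequence is a well-known case of the Wilkie inequality \cite{convex}.

\begin{lemma}\label{lem:val}
Let $K=\hcl{A}$, and let $(t_i)_{i\in I}$ be positive elements of $N$ whose values are $\Lambda$-linearly independent modulo $vK$. Then $\hcl{A\cup\{t_i:i\in I\}}$ has value group $vK+\sum_i\Lambda\,v(t_i)$.
\end{lemma}

\begin{proof}
By finite character and induction, it suffices to treat a single $t$ with $v(t)\notin vK$. For $\theta\in K$ we have $v(t)\ne v(\theta)$, so $v(t-\theta)=\min(v(t),v(\theta))$ either equals $v(t)$ or lies in $vK$. By \eqref{eq:prep}, the value group is contained in $vK+\Lambda\,v(t)$. Equality holds because the field contains $t^{\lambda}$ for all $\lambda\in\Lambda$.
\end{proof}

\section{The powers of one element are enough}\label{adding}

In this section we close $\tcl{a}$ under powers by adjoining independent elements. This is where we use that $\Rtilde$ and $\Rhat$ have the same exponents.

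\begin{lemma}\label{lem:add}
Let $a\in N\setminus M$. There are $\theta\in M$ and an independent set $B$ containing $|a-\theta|$ such that $L=\tcl{B}$ is closed under all power functions.
\end{lemma}

\begin{proof}
Whatever $B$ is, $L$ contains all real powers of its positive units. Indeed, such a unit is $u=\rho(1+\varepsilon)$ with $\rho$ a positive real and $\varepsilon\in L$ infinitesimal, and $u^s=\rho^s(1+\varepsilon)^s$ lies in $L$ because $\Rtilde$ defines restricted power functions.

If $\hcl{a}$ has value group $vM$, take $\theta=0$ and $B=\{|a|\}$. Every positive element of $L$ is then $cu$, with $c\in M$ positive and $u\in L$ a positive unit, and $(cu)^s=c^su^s\in L$ for all $s\in\R$.

Otherwise, \eqref{eq:prep} with $K=M$ gives $\theta\in M$ such that $t=|a-\theta|$ satisfies $v(t)\notin vM$. Choose a basis $S$ of $\R$ over $\Lambda$ with $1\in S$, and put
\[
B=\{t^r:r\in S\}.
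\]
As $vM$ is a real vector space, $r\,v(t)\notin vM$ for every real $r\neq0$. So the values of the elements of $B$ are $\Lambda$-linearly independent modulo $vM$. Lemma \ref{lem:val}, applied to each $B\setminus\{t^r\}$, shows that $\hcl{B\setminus\{t^r\}}$ has no element of value $v(t^r)$. Hence $B$ is independent. Applied to $B$ itself, it shows that
\[
vL\subseteq vM+\R\,v(t).
\]
Since $\Rtilde$ defines the powers with exponents in $\Lambda$, the field $L$ contains $t^r$ for every $r\in\R$. So every positive element of $L$ is $ct^ru$, with $c\in M$ positive, $r\in\R$ and $u\in L$ a positive unit. Then $(ct^ru)^s=c^s\,t^{rs}\,u^s\in L$ for all $s\in\R$.
\end{proof}

\section{Avoiding the extra generators}\label{avoid}

The last step is the argument of the example in the introduction.

\begin{lemma}\label{lem:avoid}
If $B$ is independent and $t\in B$, then $\hcl{t}\cap\tcl{B}=\tcl{t}$.
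\end{lemma}

\begin{proof}
One inclusion is clear. For the other, let $b\in\hcl{t}\cap\tcl{B}$, and take a minimal finite $C\subseteq B$ such that $t\in C$ and $b\in\tcl{C}$. Suppose that $C$ has an element $c\ne t$, and put $C'=C\setminus\{c\}$. By minimality $b\notin\tcl{C'}$, so exchange gives $c\in\tcl{C'\cup\{b\}}$. But $b\in\hcl{t}\subseteq\hcl{C'}$, so $c\in\hcl{C'}$. This contradicts the independence of $B$. Hence $C=\{t\}$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Polynomially bounded reducts of $(\Rtilde,\exp)$}\label{exp}

We now prove Theorem \ref{thm:exp}. In place of Theorem \ref{miller} we use the following, whose last assertion expresses quantifier elimination and universal axiomatizability. We extend $\log$ by $0$ for $x\le0$.

\begin{thm}[van den Dries and Speissegger {\cite[Theorem B]{multi}}]\label{ds}
Let $\Rtilde$ be a polynomially bounded o-minimal expansion of the real field which defines $\exp|_{[0,1]}$. Then $(\Rtilde,\exp)$ is o-minimal. For each $f:\R^n\to\R$ definable in $(\Rtilde,\exp)$ there are finitely many compositions $\tau_1,\dots,\tau_m$ of $\Rtilde$-definable functions, $\exp$ and $\log$ such that $f(x)\in\{\tau_1(x),\dots,\tau_m(x)\}$ for all $x$.
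\end{thm}

Let $\Rtilde$, $\Rhat$ and $\Lambda$ be as in Theorem \ref{thm:exp}. Being a reduct of $\Rhat$, the structure $\Rtilde$ is polynomially bounded. So Theorem \ref{ds} applies and $\Rhat$ is o-minimal. Replacing $\Rtilde$ by $\Rtilde^{\Lambda}$, which is still a reduct of $\Rhat$, we may assume that $k(\Rtilde)=k(\Rhat)=\Lambda$.

Let $\M\preceq\N$ now be elementary extensions of $(\Rtilde,\exp)$. The reduction to the Claim and Sections \ref{valuation} and \ref{avoid} hold without change. So does the proof of the Claim, once Theorem \ref{miller} is replaced by Theorem \ref{ds} and Lemma \ref{lem:add} by the next lemma. The sequence $(t_i)$ in its proof is a pointwise version of the logarithmic scales of Lion and Rolin \cite{LR}; see also \cite{prep} and Freni \cite{Fre}.

\begin{lemma}\label{lem:exp}
Let $a\in N\setminus M$. There are $\theta\in M$ and an independent set $B$ containing $|a-\theta|$ such that $\tcl{B}$ is closed under $\exp$ and $\log$.
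\end{lemma}

\begin{proof}
Write $x=O(y)$ if $|x|\le n|y|$ for some positive integer $n$. Since $\Rtilde$ defines $\exp|_{[0,1]}$, any field $\tcl{B}$ contains the logarithms of its positive units and the exponentials of its elements that are $O(1)$.

Call $B$ \emph{good} if it is independent and $\tcl{B}$ and $\hcl{B}$ have the same value group, which we then denote by $\Gamma_B$. The union of a chain of good sets is good. By Lemma \ref{lem:val}, exchange, and the equality $k(\Rtilde)=\Lambda$, we have:
\begin{itemize}
\item[$(*)$] if $B$ is good, $t>0$ and $v(t)\notin\Gamma_B$, then $B\cup\{t\}$ is good, with value group $\Gamma_B+\Lambda\,v(t)$.
\end{itemize}

\emph{Logarithms.} Put $a_0=a$. Given $a_i\in N\setminus M$, stop if $\hcl{a_i}$ has value group $vM$. Otherwise use \eqref{eq:prep} to choose $\theta_i\in M$ such that $t_i=|a_i-\theta_i|$ has $v(t_i)\notin vM$, and put $a_{i+1}=\log t_i$. This is not in $M$, as $M$ is closed under $\exp$. Let $A=\{|a_n|\}$ if the process stops at $a_n$, and $A=\emptyset$ if it never stops. In both cases $A$ is good and $\Gamma_A=vM$.

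We show that the $v(t_i)$ are $\Lambda$-linearly independent modulo $vM$. For $c\in M$ we have $v(a_i-c)=\min(v(t_i),v(\theta_i-c))\le v(t_i)$, that is,
\begin{equation}\label{eq:best}
t_i=O(a_i-c)\quad\text{for all }c\in M.
\end{equation}
For $i\geq1$ the element $t_i$ is infinite, since otherwise $t_{i-1}=e^{\theta_i}e^{\pm t_i}$ would have its value in $vM$. Also $t_{i+1}=O(\log t_i)$, by \eqref{eq:best} with $c=0$. Hence $t_1>t_2>\cdots$. A nontrivial linear relation modulo $vM$ can be written as
\[
v(t_i)+\sum_{j>i}\lambda_j\,v(t_j)=v(c),
\]
with a finite sum and $c\in M$ positive. As $v(t_i)\notin vM$, the sum is not empty, so $t_{i+1}$ is defined. Taking logarithms gives
\[
a_{i+1}-\log c=-\sum_{j>i}\lambda_j\log t_j+O(1)=O(\log t_{i+1}).
\]
Then $t_{i+1}=O(\log t_{i+1})$ by \eqref{eq:best}, which is impossible as $t_{i+1}$ is infinite.

By $(*)$, the set $B_0$ obtained by adding all the $t_i$ to $A$ is therefore good, with value group $vM+\sum_i\Lambda\,v(t_i)$. It contains $|a|$ or $|a-\theta_0|$. Each positive element of $\tcl{B_0}$ is a finite product $cu\prod_i t_i^{\lambda_i}$, with $c\in M$ positive, $\lambda_i\in\Lambda$, and $u$ a positive unit in $\tcl{B_0}$. This field contains every $a_{i+1}=\log t_i$, so it is closed under $\log$.

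\emph{Exponentials.} By Zorn's lemma there is a good $B\supseteq B_0$ which is maximal subject to $L=\tcl{B}$ being closed under $\log$. Let $x\in L$, and suppose that $v(e^x)\notin vL$. By $(*)$, the set $B\cup\{e^x\}$ is good, and each positive element of $L'=\tcl{B\cup\{e^x\}}$ is $ye^{\lambda x}u$, with $y\in L$ positive, $\lambda\in\Lambda$ and $u\in L'$ a positive unit. Its logarithm $\log y+\lambda x+\log u$ lies in $L'$, contradicting the maximality of $B$. So $v(e^x)=v(y)$ for some positive $y\in L$. Then $x-\log y$ lies in $L$ and is $O(1)$, and so $e^x=y\,e^{x-\log y}\in L$.
\end{proof}

\end{document}
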